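# Scaling limits of loop-erased random walk without pointwise recurrence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cao constructed the scaling limit of loop-erased random walk (LERW) on resistance spaces and asked whether pointwise recurrence can be dropped. We show that it can. Consider Markov chains on a doubling metric space that converge as curves and satisfy a Harnack inequality. If two independent copies intersect with uniformly positive probability at every scale, then the loop erasures converge to a simple curve, whose law depends only on the limiting process. Finitely many branches of the associated spanning tree converge jointly. As applications, LERW has a scaling limit on every generalized Sierpiński carpet in every dimension, and LERW on a supercritical percolation cluster of $\mathbb Z^3$ has almost surely the same limit as on $\mathbb Z^3$.

## 1. Introduction

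### 1.1 Known results

In the plane, LERW converges to $\mathrm{SLE}_2$ [LSW]. Yadin and Yehudayoff [YY] extended this to planar graphs whose random walk converges to Brownian motion.

Kozma [K] constructed the limit on $\mathbb Z^3$, by a comparison method that requires power-law convergence rates. Sapozhnikov and Shiraishi [SS] proved that this limit is simple, and Li and Shiraishi [LS] proved convergence in the natural parametrization. Recently Cai [Cai] in the plane, and Cai, Li and Shiraishi [CLS] in $\mathbb R^3$, characterized the limit through the Brownian loop soup. This gives a new proof of convergence on $\mathbb Z^3$. The paper [CLS] also announces work with Croydon on universality of the three-dimensional uniform spanning tree, which may overlap with our Corollary 1.4.

On fractals, the Sierpiński gasket was treated in [HM, STW]. The most general result is due to Cao [Cao], who proved convergence for trace chains on local resistance spaces and for planar Sierpiński carpet graphs. His method requires the diffusion to hit points, and he singles out the removal of this condition as a goal.

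### 1.2 New results

All sets lie in a compact convex subset $M$ of a Banach space, with metric $d$. Every compact metric space embeds isometrically in such a set. Discrete paths are interpolated linearly. Curves are taken modulo reparametrization, with the uniform distance minimized over parametrizations.

For each $n$, let $Z_n\subset V_n\subset M$ be finite sets. Let $X$, *the walk*, be a Markov chain on $V_n$ with transition matrix $p_n$ and laws $P^n_x$. It need not be reversible. It reaches $Z_n$ almost surely from every vertex and is stopped there. Its jumps have length at most $\xi_n$, where $\xi_n\to0$. Write $B(z,r)$ for closed balls in $V_n$ and $\tau_F$ for the entrance time of $F$.

We always assume:

**(C)** $V_n\to K$ and $Z_n\to Z$ in the Hausdorff metric. There are laws $(P_x)_{x\in K}$ of a random curve $\omega$ such that $P^n_{x_n}\Rightarrow P_x$ whenever $x_n\to x$. For $x\in Z$, the curve is constant.

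In addition we assume one of the following two conditions. The first is the main one.

**(G)** There is $C_0\ge4$ such that $|V_n|\le\xi_n^{-C_0}$ and the following hold for all $n$, $z\in V_n$ and $r\ge\xi_n$.

- **(D)** $B(z,2r)$ is covered by $C_0$ balls of radius $r$.
- **(H)** If $d(z,Z_n)>C_0r$ and $h\ge0$ is harmonic on $B(z,C_0r)$, then $\max_{B(z,r)}h\le C_0\min_{B(z,r)}h$.
- **(I)** If $d(z,Z_n)>C_0r$, then two independent walks, started at any points of $B(z,2r)$ and stopped on leaving $B(z,C_0r)$, have a common vertex in $B(z,r)$ with probability at least $1/C_0$.

**(P)** For every $\rho>0$,
$$\lim_{\delta\to0}\limsup_n\max_{d(x,y)\le\delta}P^n_x\big(\operatorname{diam}X[0,\tau_{\{y\}\cup Z_n}]>\rho\big)=0.$$

Choose a successor for each vertex outside $Z_n$, independently according to $p_n$, and condition on there being no cycle. This is *Wilson's tree* rooted at $Z_n$. For simple random walk it is the wired uniform spanning tree. Let $\gamma_v$ be its branch from $v$ to $Z_n$. By Wilson's algorithm [W], the tree can be built by successively adding loop-erased walks, and their starting points may be chosen adaptively. In particular, $\gamma_v$ is a LERW from $v$.

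**Theorem 1.1.** *Assume (C), and either (G) or (P). If $x^i_n\to x^i$ for $1\le i\le m$, then $(\gamma_{x_n^1},\dots,\gamma_{x_n^m})$ converges in law. Each limit curve is simple and meets $Z$ only at its endpoint. The limit law depends only on $K$, $Z$, $(P_x)$ and the points $x^i$.*

The main estimate says that all branches of the tree are easy to hit. Let $\gamma_v[r]$ be the part of $\gamma_v$ before it first leaves $B(v,r)$. Given the tree, put
$$b_n(\delta,r)=\max_{d(v,y)\le\delta}P^n_y\big(X[0,\tau_{\gamma_v[r]\cup Z_n}]\not\subset B(v,r)\big).$$

**Theorem 1.2.** *Under the same assumptions, $\lim_{\delta\to0}\limsup_n E\,b_n(\delta,r)=0$ for every $r>0$.*

Now let $K\subset[0,1]^D$, $D\ge2$, be a generalized Sierpiński carpet as defined in [BBKT], with Hausdorff dimension $d_f$ and walk dimension $d_w$. Let $V_n$ be the set of centres of its level-$n$ cubes. Two centres are adjacent when their cubes share a face. Let $Z$ be a nonempty union of cells of some fixed level, and let $Z_n$ consist of the vertices in the corresponding cubes.

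**Corollary 1.3.** *On every generalized Sierpiński carpet, the loop erasure of simple random walk from $x_n\to x$ to $Z_n$ converges in law to a simple curve. If $d_f<2d_w$, all conclusions of Theorem 1.1 hold. If $d_f\ge2d_w$, the limit is Brownian motion on $K$ stopped at $Z$.*

Carpets with $d_f\ge d_w$ are not resistance spaces. An example is the three-dimensional carpet obtained by removing the middle one of 27 subcubes.

**Corollary 1.4.** *Let $\mathcal C$ be the infinite cluster of supercritical bond percolation on $\mathbb Z^3$. For almost every $\mathcal C$, LERW on $n^{-1}\mathcal C$, started at $x_n\to x$ and stopped on leaving the unit ball, converges to the same limit as on $n^{-1}\mathbb Z^3$. The same holds jointly for finitely many branches of the wired uniform spanning tree.*

**Remarks.**

1. Condition (P) is included to cover resistance spaces. For the trace chains of [Cao, Theorem 1.2], it follows from Lemma 3.5 there. Condition (C) follows from that lemma and the long-jump estimate of §4.2 there. One rounds the exit point to a finite net and suppresses the long jumps, which have probability $o(1)$.
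2. Condition (I) cannot be omitted. Replace each vertex of $n^{-1}\mathbb Z^3$ by $n^5$ nearby copies, and choose a fresh copy at every step. All other assumptions hold, but with high probability the walk has no loops. Alternating this chain with the ordinary walk destroys convergence.
3. We do not treat the natural parametrization.

### 1.3 Method and credit

Section 4 adapts Cai's idea [Cai, CLS] of testing the unknown limit against a loop-erased family of walks, so as to recover all mixed moments of a function that determines it. We build the test set inside Wilson's tree and use hitting probabilities in place of Green functions. No continuum loop soup is needed.

That argument requires hittability, which in $\mathbb Z^3$ comes from lattice estimates [K, SS]. Our main new argument, in Section 3, compares two bounds. A piece of LERW that is hard to hit is fairly likely to carry no large erased loop. On the other hand, the walk is extremely unlikely to cross many annuli without erasing a large loop. We also use the intersection argument of Lyons, Peres and Schramm [LPS], which rests on weights due to Salisbury, and Schramm's net and quasi-loop arguments [S].

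## 2. Preliminaries

**Oscillation counts.** For a path $w$, let $N_s(w)$ be the largest $k$ for which there are times $u_1<\dots<u_k$ with $d(w_{u_i},w_{u_{i+1}})>s$ for all $i<k$. This count is subadditive under concatenation, and loop erasure does not increase it. Random curves in $M$ are tight if and only if each $N_s$ is tight [AB].

By (C) and compactness, for each $s$ there is $m$ such that $\max_xP^n_x(N_s(X)>m)\le1/2$ for large $n$. Restarting whenever the count exceeds $m$ gives
$$\limsup_n\max_xE^n_xN_s(X)<\infty.\tag{2.1}$$
In particular, the loop erasures are tight.

**Regular sets.** For nonempty $F\subset V_n$, put
$$e_n(F;\delta,\rho)=\max_{d(y,F)\le\delta}P^n_y\big(\operatorname{diam}X[0,\tau_{F\cup Z_n}]>\rho\big).$$
A sequence $F_n$, possibly defined only along a subsequence, is *regular* if $\lim_{\delta\to0}\limsup_ne_n(F_n;\delta,\rho)=0$ for all $\rho>0$. A compact set is *regular* if it is the Hausdorff limit of such a sequence. Finite unions of regular sequences are regular. By (C) and compactness, $Z_n$ is regular.

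**Loops.** The loop measure $\mu$ gives a rooted loop $(v_0,\dots,v_k=v_0)$ in $V_n\setminus Z_n$ the mass $k^{-1}\prod p_n(v_{i-1},v_i)$. We use two standard identities; see [L].

Let $\gamma=\mathrm{LE}(X)$ have vertices $\gamma(0),\gamma(1),\dots$. Put $t_0=0$, and let $t_{i+1}-1$ be the last visit to $\gamma(i)$. The loop erased at $\gamma(i)$ is $\ell_i=X[t_i,t_{i+1}-1]$. Given $\gamma$, these loops are independent, and for any sets $B_i\ni\gamma(i)$,
$$P(\ell_i\subset B_i\ \forall i\mid\gamma)=\exp\Big(-\sum_i\mu\{\ell:\gamma(i)\in\ell,\ \ell\cap\gamma[0,i)=\emptyset,\ \ell\not\subset B_i\}\Big).\tag{2.2}$$
The families of loops in this sum are disjoint.

Next let $D\subset V_n\setminus Z_n$, and let $A,B$ be disjoint. Let $Q(y,b)$ be the probability that the walk from $y$ visits $A$ and afterwards first visits $B$ at $b$, all without leaving $D$. Rooting a loop at the end of one of its $k$ passages from $A$ to $B$ gives
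$$\mu\{\ell\subset D:\ell\text{ meets }A\text{ and }B\}=\sum_{k\ge1}\frac1k\operatorname{tr}Q^k,\qquad \operatorname{tr}Q^k=\sum_{b\in B}Q^k(b,b).\tag{2.3}$$
Each function $Q^k(\cdot,b)$ is harmonic on $D\setminus A$.

**Lemma 2.1.** *Given $\rho,\varepsilon>0$, there is $\delta>0$ such that the following holds for large $n$. If $d(z,Z_n)>\rho$ and $h\ge0$ is harmonic on $B(z,\rho)$, then $h(x)\le(1+\varepsilon)h(y)$ for all $x,y\in B(z,\delta)$.*

*Proof.* Under (P), stop the walk from $y$ when it hits $x$ or leaves $B(z,\rho)$.

Under (G), apply (H) to $(\max h-h)_+$ and $(h-\min h)_+$, with the extrema taken over $B(z,2C_0r)$. This gives
$$\operatorname{osc}_{B(z,r)}h\le\tfrac{C_0-1}{C_0+1}\operatorname{osc}_{B(z,2C_0r)}h.$$
Iterate from $B(z,\rho/C_0)$, where the oscillation is at most $C_0$ times the minimum. ∎

## 3. Every branch is hittable

Under (P), Theorem 1.2 is immediate because $v\in\gamma_v[r]$. In this section we assume (C) and (G).

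Constants $C,c$ depend only on $C_0$. Constants with a parameter as subscript may also depend on that parameter and on the sequence of chains. Estimate (3.1) and Lemmas 3.1–3.3 are asserted when their smallest radius is at least $C\xi_n$ and the distance from the centre to $Z_n$ is at least $C$ times their largest radius.

Iterating (I) shows that for $\lambda\ge1$ and $y\in B(z,\lambda s)$,
$$P^n_y\big(X\text{ reaches }B(z,s)\text{ before leaving }B(z,C_0\lambda s)\big)\ge c_\lambda.\tag{3.1}$$

### 3.1 Crossings and loop masses

**Lemma 3.1.** *A walk started in $B(x,\lambda s)$ and stopped on leaving it satisfies $EN_s\le C_\lambda$. The constant depends only on $\lambda$ and $C_0$.*

*Proof.* Let $r=s/(2C_0)$, and let $z_0$ be the starting point. Since $Z_n$ is accessible, there are vertices $z_1,\dots,z_m$ with $d(z_{i-1},z_i)\le r$ and $d(z_m,x)>\lambda s+r$. Take $m$ minimal. Then the even-indexed points lie in $B(x,\lambda s+2r)$ and are more than $r$ apart. By (D), $m\le m_\lambda$.

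By (I), with probability at least $C_0^{-m}$ the walk visits $B(z_1,r),\dots,B(z_m,r)$ in turn, with its $i$th leg inside $B(z_i,C_0r)$. Each leg has diameter at most $s$, so the walk exits with $N_s\le m_\lambda$. Restart whenever the count exceeds $m_\lambda$. ∎

Suppose $d(z,Z_n)\ge\rho/2$, where $\rho\le1$, and let $R=\rho/C$ with $C$ large. Let $w$ be a walk from $B(z,R)$ stopped on leaving $B(z,2R)$. Cut $w$ whenever it has moved more than $2s$ from the previous cut. There are at most $N_{2s}(w)$ pieces, and each starts at a stopping time. Lemma 3.1 therefore gives $EN_s(w)\le C\,EN_{2s}(w)$ for $C\xi_n\le s\le R$. Hence $EN_s(w)\le C(R/s)^C$.

By (2.1), the whole walk makes a bounded expected number of such excursions $w$. Thus, for large $n$, any starting point, and $C\xi_n\le\delta\le R$,
$$E\,\#\{\text{passages from }B(z,\delta)\text{ to }B(z,2\delta)^c\}\le C_\rho\delta^{-C}.\tag{3.2}$$
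Also, (H) bounds $\operatorname{tr}Q^k$ by $C_0Q^k(z,B)$ when $B=B(z,R/2C_0)$ and $A=B(z,R/2)^c$. So (2.3) and (2.1) give
$$\mu\{\ell:\ell\text{ meets }B(z,R/2C_0)\text{ and }B(z,R/2)^c\}\le C_\rho.\tag{3.3}$$

Put $C_1=4C_0$. For $\beta\subset V_n$ define
$$h(\beta;z,r)=\min_{y\in B(z,r)}P^n_y\big(X\text{ hits }\beta\text{ before leaving }B(z,C_1r)\big).$$

**Lemma 3.2.** *For $0<\lambda\le1$,*
$$\mu\{\ell\subset B(z,r):\operatorname{diam}\ell>\lambda r,\ \ell\cap\beta\ne\emptyset\}\le C_\lambda\,h(\beta;z,r).$$
*The constant depends only on $\lambda$ and $C_0$.*

*Proof.* Let $s=\lambda r/(10C_0)$. Cover $B(z,r)$ by $C_\lambda$ balls $B=B(b,s)$ with $b\in B(z,r)$. Each loop in question meets both $B$ and $A=\beta\setminus B(b,2C_0s)$ for one of these balls.

Apply (2.3) with $D=B(z,2r)$. Let $g(y)$ be the probability of hitting $A$ from $y$ before leaving $D$. By (H), $\operatorname{tr}Q^k\le C_0Q^k(b,B)$. The Markov property at $\tau_A$ and Lemma 3.1 give $\sum_kQ^k(b,B)\le C_\lambda g(b)$.

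By (3.1), a walk from $B(z,r)$ reaches $B$ inside $B(z,C_1r)$ with probability at least $c_\lambda$. On $B$ we have $g\ge g(b)/C_0$ by (H). Therefore $g(b)\le C_\lambda h(\beta;z,r)$. ∎

### 3.2 Erasures occur whatever the past

Write $\zeta_t=\mathrm{LE}(X[0,t])$, and let $|\zeta_t|$ be its number of edges. Call a time interval $[t,t']$ *erased* if $|\zeta_{t'}|\le|\zeta_u|$ for all $u\in[t,t']$. We have $t_i\le u<t_{i+1}$ exactly when $\min_{u'\ge u}|\zeta_{u'}|=i$. So an erased interval is part of a single loop $\ell_i$.

**Lemma 3.3.** *Let $C_2=4C_0^3$. Condition on the walk up to a stopping time $\sigma$, and let $x=X_\sigma$. With probability at least $c$, there is an erased interval $[t,t']$ between $\sigma$ and the next exit from $B(x,C_2s)$ such that $\operatorname{diam}X[t,t']>s$.*

*Proof.* Let $\sigma_1<\sigma_2$ be the next exit times from $B(x,C_0s)$ and $B(x,2C_0s)$. Let $\zeta^*$ be the longest common initial segment of the paths $\zeta_t$, $\sigma_1\le t\le\sigma_2$. If $t'$ is the first visit to $\zeta^*$ after $\sigma_2$, then $[\sigma_1,t']$ is erased and $\operatorname{diam}X[\sigma_1,t']>s$. It suffices to show that such a visit occurs in time with probability at least $c$.

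By (H), the exit distribution of $B(x,3C_0^2s)$ from $X_{\sigma_2}$ dominates $C_0^{-1}$ times the one from $x$. After that exit, (3.1) brings the walk back to $B(x,s)$ inside $B(x,C_2s)$ with probability at least $c$. So, given $X[0,\sigma_2]$, the law of the return point dominates $c\nu$. Here $\nu$ is a probability measure on $B(x,s)$ that depends only on $x$ and $s$.

Let $Y$ be an independent walk started from $\nu$ and stopped on leaving $B(x,2C_0s)$. It remains to prove
$$P(Y\cap\zeta^*\ne\emptyset)\ge c.\tag{3.4}$$

We follow [LPS]. Call $(i,j)$ a *meeting* if $\sigma\le i<\sigma_1$, $Y[0,j]\subset B(x,C_0s)$ and $X_i=Y_j$. By (I), the probability $\pi$ that there is a meeting is at least $1/C_0$. Let $a_{ij}$ be the indicator that $(i,j)$ is the lexicographically first meeting, and put
$$w_{ij}=E\big[a_{ij}\mid X[0,i],Y[0,j]\big].$$
This weight vanishes unless $(i,j)$ is a meeting, and $E\sum w_{ij}=\pi$.

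The dual form of Doob's inequality states that $\|\sum_iE[f_i\mid\mathcal F_i]\|_2\le2\|\sum_if_i\|_2$ for $f_i\ge0$. Apply it to the filtration of $X$ with all of $Y$ known, and then to the filtration of $Y$ with all of $X$ known. By independence, this gives $E(\sum w_{ij})^2\le16\pi$.

At a meeting, consider the earliest vertex of $\zeta_i$ visited by $X[i,\sigma_2]$, and the earliest vertex of $\zeta_i$ visited by $Y$ from time $j$ on. Given the two pasts, these vertices are independent and identically distributed. Let $I_{ij}$ indicate that the second is no later along $\zeta_i$ than the first. Its conditional expectation is at least $1/2$.

The part of $\zeta_i$ up to the first of these vertices survives until $\sigma_2$, so it lies in $\zeta^*$. Hence $I_{ij}=1$ implies that $Y$ meets $\zeta^*$. The variable $\sum w_{ij}I_{ij}$ has mean at least $\pi/2$ and second moment at most $16\pi$. It is therefore positive with probability at least $\pi/64$. This proves (3.4). ∎

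### 3.3 One branch

**Proposition 3.4.** *Fix $\rho\in(0,1]$ and $q\ge1$. There are $a,\delta_0>0$ such that the following holds for large $n$, $x\in V_n$ and $\sqrt{\xi_n}\le\delta\le\delta_0$. With probability at least $1-\delta^q$, every $v\in\gamma_x$ with $d(v,Z_n)\ge\rho$ is **$\delta$-good**, meaning that*
$$\max_{y\in B(v,\delta/2)}P^n_y\big(X\text{ leaves }B(v,\delta^{1/3})\text{ before hitting }\gamma_v[\delta^{1/3}]\big)\le\delta^a.$$

*Proof.* Realize $\gamma=\gamma_x$ as $\mathrm{LE}(X)$. Fix $z$ with $d(z,Z_n)\ge\rho/2$. Put $L=\log(1/\delta)$ and $r_j=2^j\delta$.

A *crossing* is a subpath $\beta=\gamma[i_0,i_1)$ such that $\gamma(i_0)\in B(z,\delta)$ and $i_1$ is the first later index outside $B(z,\sqrt\delta)$. Define
$$H(\beta)=\sum_{j\ge0:\ r_j\le4\sqrt\delta}h(\beta;z,r_j).$$
Let $0<\lambda\le1/(16C_2)$. We choose $\lambda$ below, and $\delta_0$ after $\lambda$. Put $d_i=\max\{\delta,d(\gamma(i),z)\}$. Call $\beta$ *bare* if $\ell_i\subset B(\gamma(i),\lambda d_i)$ for all $i_0\le i<i_1$.

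*Step 1. For every crossing $\beta$,*
$$P(\beta\text{ is bare}\mid\gamma)\ge\exp\big(-C_\rho-CL-C_\lambda H(\beta)\big).\tag{3.5}$$
By (2.2), it suffices to bound the mass of loops $\ell$ that contain a vertex $v\in\beta$ with $\operatorname{diam}\ell>\lambda\max\{\delta,d(v,z)\}$. For such a loop let $j\ge0$ be minimal with $\ell\subset B(z,r_j)$. There are three cases.

- Loops with $r_j>R$ have total mass at most $C_\rho$, by (3.3).
- Loops with $r_j\le R$ and $\operatorname{diam}\ell>r_j/4$ have mass at most $C$ for each $j$, by Lemma 3.2. There are at most $CL$ such values of $j$.
- For any other loop, either $j=0$ or $d(v,z)>r_j/4$. Hence $r_j\le4\sqrt\delta$ and $\operatorname{diam}\ell>\lambda r_j/4$. By Lemma 3.2, these loops have total mass at most $C_\lambda H(\beta)$.

*Step 2. We have*
$$P(\text{some crossing is bare})\le C_\rho\,\delta^{-C+c/\lambda}.\tag{3.6}$$
Put $R_k=4\delta(1+16C_2\lambda)^k$ and $s_k=8\lambda R_k$, so that $R_{k+1}=R_k+2C_2s_k\le 2R_k$. Consider the indices $k\ge0$ with $R_{k+1}\le\sqrt\delta$. There are at least $cL/\lambda$ of them.

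Let $\sigma$ be the end of one of the passages counted in (3.2). At the first exit from $B(z,R_k)$ after $\sigma$, start a trial. It succeeds if the event of Lemma 3.3 occurs at scale $s_k$. This trial ends inside $B(z,R_{k+1})$, before the next one starts. So all trials fail with conditional probability at most $(1-c)^{cL/\lambda}$.

Suppose $\gamma[i_0,i_1)$ is bare. The first exit from $B(z,2\delta)$ after $t_{i_0}$ is the end of a passage, and all its trials take place during $[t_{i_0},t_{i_1})$. If trial $k$ succeeded, some $\ell_i$ with $i_0\le i<i_1$ would meet $B(z,2R_k)$ and have diameter greater than $s_k$. But bareness then gives $d_i\le2R_k+\lambda d_i$, so $d_i\le4R_k$ and
$$\operatorname{diam}\ell_i\le2\lambda d_i\le s_k.$$
Thus all these trials fail. Summing over passages with (3.2) proves (3.6).

*Step 3.* On the event that some crossing has $H(\beta)\le L/C_\lambda$, apply (3.5) to the first such crossing. Comparing with (3.6),
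$$P\big(\text{some crossing has }H(\beta)\le L/C_\lambda\big)\le C_\rho\,\delta^{-C+c/\lambda}.$$
The constants $C,c$ in the exponent do not depend on $\lambda$. Sum over the admissible points $z$ of a $\delta/2$-net, which has at most $\delta^{-C}$ points. For $\lambda$ and then $\delta_0$ small enough, the total is at most $\delta^q$.

Finally, suppose $H(\beta)>L/C_\lambda$. Fix $m$ with $2^m\ge2C_1$. A walk leaving $B(z,C_1r_j)$ lands in $B(z,r_{j+m})$. Apply the Markov property along the residue class of $j$ modulo $m$ that contributes most to $H(\beta)$. It follows that a walk from $B(z,\delta)$ leaves $B(z,4C_1\sqrt\delta)$ before hitting $\beta$ with probability at most $e^{-H(\beta)/m}\le\delta^a$, where $a=1/(mC_\lambda)$.

Given $v$, apply this to a net point within $\delta/2$ of $v$ and to the crossing that starts at $v$. ∎

### 3.4 Proof of Theorem 1.2

Fix a small $\rho>0$. Let $\delta_k=2^{-k}$, and let $k_n$ be the largest $k$ with $\delta_k\ge\sqrt{\xi_n}$. For $k\le k_n$, choose a $\delta_k/2$-net $\mathcal N_k$ of $V_n$. Put $\mathcal N_{k_n+1}=V_n$. By (G) we may assume $|\mathcal N_k|\le\delta_k^{-C}$ in all cases. Let $T_k$ be the union of $Z_n$ and the branches from $\mathcal N_k$. Below, $k$ is large in terms of $\rho$ and $r$.

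Use Proposition 3.4 with $q$ large. With probability at least $1-\delta_k$, every $v\in T_k$ with $d(v,Z_n)\ge\rho$ is both $\delta_k$-good and $\delta_k^{1/5}$-good. Condition on the branches from $\mathcal N_k$, and suppose this event holds.

From any $y$ with $d(y,Z_n)\ge2\rho$, the walk then hits $T_k$ inside $B(y,2\delta_k^{1/3})$ with probability at least $1/2$. Now run a walk from any vertex until it hits $T_k$. After first reaching distance $3\rho$ from $Z_n$, it moves more than $\delta_k^{1/4}$ with probability at most $C\exp(-c\delta_k^{-1/12})$.

Apply Wilson's algorithm and take a union bound over $\mathcal N_{k+1}$. With total failure probability at most $2\delta_k$, we also obtain the following: for every $v\in T_{k+1}$ with $d(v,Z_n)\ge3\rho$, the branch $\gamma_v$ reaches $T_k$ inside $B(v,2\delta_k^{1/4})$.

Combine these statements for the levels $k,\dots,k_n$. With probability at least $1-4\delta_k$, for every $v\in V_n$ with $d(v,Z_n)\ge4\rho$, the branch $\gamma_v$ reaches a $\delta_k^{1/5}$-good vertex $v'$ before leaving $B(v,C\delta_k^{1/4})$. Then
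$$B(v,\delta_k)\subset B(v',\delta_k^{1/5}/2),\qquad \gamma_{v'}[\delta_k^{1/15}]\subset\gamma_v[r].$$
The remaining vertices are close to $Z_n$. Hence
$$\limsup_nE\,b_n(\delta_k,r)\le4\delta_k+\delta_k^{a/5}+\limsup_ne_n(Z_n;5\rho,r/2).$$
Let $k\to\infty$ and then $\rho\to0$. ∎

## 4. Proof of Theorem 1.1

### 4.1 Subsequential limits are simple

Let $\gamma=\mathrm{LE}(X)$ be the first branch in Wilson's algorithm. Fix $\rho>0$. A *quasi-loop* is a triple of indices $a<c<b$ with $d(\gamma(a),\gamma(b))\le\delta$ and $d(\gamma(a),\gamma(c))>\rho$. Take $\delta\le r\le\rho/10$. A quasi-loop with $d(\gamma(a),Z_n)\le4r$ has probability at most $e_n(Z_n;4r,\rho)$.

For a path $w$, define its *marks* by $i_0=0$ and by letting $i_{j+1}$ be the first index after $i_j$ outside $B(w(i_j),r)$. There are at most $N_r(w)$ marks. Put $\alpha_j(w)=w[i_j,i_{j+1})$. Let $\beta_j(w)$ be the part of $w$ from $i_j$ until just before it leaves $B(w(i_j),2r)$. Let $\sigma_k$ be the marks of $X$; these are stopping times.

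Consider a quasi-loop with $d(\gamma(a),Z_n)>4r$, and choose $j$ with $\gamma(a)\in\alpha_j(\gamma)$. The path $\beta_j(\gamma)$ ends before index $c$. Some $\sigma_k$ lies in $(t_c,t_b]$, and $\zeta_{\sigma_k}=\mathrm{LE}(X[0,\sigma_k])$ begins with $\gamma[0,c]$. So $\gamma$ and $\zeta_{\sigma_k}$ have the same $\alpha_j$ and $\beta_j$. From time $\sigma_k$ on, the walk comes within $\delta$ of $\alpha_j$ but never visits $\beta_j$.

For $v\in\alpha_j$ we have $\gamma_v[r]\subset\beta_j$ and $B(v,r)\cap Z_n=\emptyset$. If $b_n(\delta,r)\le\varepsilon$, a walk from any point within $\delta$ of $\alpha_j$ therefore hits $\beta_j$ with probability at least $1-\varepsilon$. This last property is determined by $\zeta_{\sigma_k}$. Applying the Markov property for each $j,k<N$ gives
$$P(\text{quasi-loop})\le e_n(Z_n;4r,\rho)+P(N_r(X)>N)+P(b_n(\delta,r)>\varepsilon)+N^2\varepsilon.$$
Choose $r,N,\varepsilon,\delta$ in that order. The upper limit in $n$ becomes arbitrarily small, so every subsequential limit is simple. By regularity of $Z_n$, it meets $Z$ only at its endpoint.

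### 4.2 Regular sets

**Lemma 4.1.**

(a) *Let $F^j_n\to F^j$, $1\le j\le k$, be regular sequences, and let $x_n\to x$. Cut the walk at its first visit to $F_n^1\cup Z_n$, then at its next visit to $F^2_n\cup Z_n$, and so on. The pieces converge jointly in law to the corresponding pieces of $\omega$ under $P_x$.*

(b) *Every regular compact set is the limit of a regular sequence defined for all large $n$.*

(c) *Every neighbourhood of a nonempty compact set $S_0\subset K\setminus Z$ contains a regular set $S\supset S_0$.*

*Proof.* (a) Couple the walks so that they converge to $\omega$ almost surely, uniformly in suitable parametrizations. Let $\tau_n$ and $\tau$ be the first cutting times. Hausdorff convergence gives $\liminf\tau_n\ge\tau$.

For fixed $\delta$ and large $n$, the walk has come within $\delta$ of $F_n^1\cup Z_n$ by time $\tau$. Apply the Markov property at the first time it does so. The part of the walk between $\tau$ and $\tau_n$ then has diameter greater than $\rho$ with probability at most $e_n(F^1_n\cup Z_n;\delta,\rho)+o(1)$. So the first piece and the remainder both converge in probability. Repeat the argument on the remainder.

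(b) Let $F_n\to F$ be regular along a subsequence, and put $f(\delta,\rho)=\limsup e_n(F_n;2\delta,\rho)$. By (a), $P_y(\operatorname{diam}\omega[0,\tau_{F\cup Z}]>\rho)\le f(\delta,\rho)$ whenever $d(y,F)\le\delta$.

For fixed $a>0$, put $F_n^a=\{v\in V_n:d(v,F)\le a\}$. By (C) and compactness, along the full sequence,
$$\limsup_n\max_{d(y,F)\le\delta}P^n_y\big(\operatorname{diam}X[0,\tau_{F_n^a\cup Z_n}]>2\rho\big)\le f(\delta,\rho).$$
A diagonal argument over rational $\delta,\rho$ shows that $F_n^{a_n}$ is regular and converges to $F$, provided $a_n\to0$ slowly enough.

(c) Under (P), every nonempty compact set is regular. Under (G), take $r$ small and define subsets of $V_n$ by
$$S_n^0=\{v:d(v,S_0)\le r\},\qquad S_n^{i+1}=\{v:d(v,S_n^i)\le2^{-i}r\},\qquad S_n=\bigcup_iS_n^i.$$
For every $v\in S_n$ and $i\ge0$, the set $S_n$ contains a ball of radius $2^{-i}r$ whose centre is within $2^{1-i}r$ of $v$. By (3.1), a walk started near $v$ has a fixed positive chance of hitting $S_n$ at each scale in a geometric sequence. So $S_n$ is regular. Any subsequential limit contains $S_0$ and lies within $3r$ of it. ∎

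We record a consequence. Let $F_n\supset Z_n$ be a convergent regular sequence. By (a), the walk stopped at $F_n$ satisfies (C), and it inherits (G) or (P). So Theorem 1.2 applies to the tree rooted at $F_n$.

Suppose that $W_n$ is a random set and that $W_n\cup Z_n$ is the union of $F_n$ and some branches of this tree. Then $e_n(W_n;\delta,2r)\le b_n(\delta,r)$. Apply Skorokhod's theorem, along a subsequence, to $W_n$ together with the array $(e_n(W_n;1/i,1/j))_{i,j}$. The limiting array decreases in $i$, and its expectations tend to zero. We conclude:

**(R)** *Along a further subsequence, the sets $W_n$ can be coupled so that they almost surely form a convergent regular sequence.*

### 4.3 The loop kernel

For $A,B\subset V_n$ with $A\supset Z_n$, put
$$\kappa_n(A,B)=\mathbf 1_{\{A\cap B=\emptyset\}}\exp\big(-\mu\{\ell:\ell\text{ meets }A\text{ and }B\}\big).$$

We define its limit using only $(P_x)$. For each $j$, fix a finite continuous partition of unity $(\phi_{ji})_i$ on $M$ whose supports have diameter at most $1/j$. Discard the functions whose supports miss $K$, and choose $y_{ji}\in K\cap\operatorname{supp}\phi_{ji}$.

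For disjoint compact sets $A\supset Z$ and $B$ in $K$, put $\theta_0=0$. Let $\theta_k$ be the first visit of $\omega$ to $B$ after its first visit to $A$ after $\theta_{k-1}$. Define
$$q_k=\limsup_{j\to\infty}\sum_iE_{y_{ji}}\big[\phi_{ji}(\omega(\theta_k));\ \theta_k<\infty\big],\qquad\kappa(A,B)=\exp\Big(-\sum_{k\ge1}\frac{q_k}k\Big).\tag{4.1}$$
Put $\kappa(A,B)=0$ if $A\cap B\ne\emptyset$. This is a Borel function of $(A,B)$.

**Lemma 4.2.** *If $A_n\supset Z_n$ and $B_n$ are regular sequences with disjoint limits $A$ and $B$, then $\kappa_n(A_n,B_n)\to\kappa(A,B)>0$.*

*Proof.* Use (2.3) with $D=V_n\setminus Z_n$, and choose $y^n_{ji}\to y_{ji}$. Given $\varepsilon>0$, take $j$ large and then $n$ large. By Lemma 2.1, for all $k$ simultaneously, $\operatorname{tr}Q^k$ is within a factor $1+\varepsilon$ of
$$\sum_i\sum_{b\in B_n}Q^k(y^n_{ji},b)\,\phi_{ji}(b).$$
By Lemma 4.1(a), this converges to the sum in (4.1). Hence $\operatorname{tr}Q^k\to q_k$.

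The same comparison with one fixed $j$, together with (2.1), bounds $\sum_k\operatorname{tr}Q^k$ uniformly for large $n$. So the series in (2.3) are bounded and have uniformly small tails. ∎

Fix $x_n\to x$, and let $\Gamma_n=\gamma_{x_n}\cup Z_n$. Let $\Gamma$ be any subsequential limit in law. By (R), $\Gamma$ is almost surely regular.

**Lemma 4.3.** *For every regular set $B$,*
$$E\,\kappa(\Gamma,B)=\Phi(B),\qquad\text{where }\Phi(B)=\mathbf 1_{\{B\cap Z=\emptyset\}}P_x(\omega\cap B=\emptyset).$$

*Proof.* We may assume $B\cap Z=\emptyset$. Take $B_n\to B$ as in Lemma 4.1(b). By (2.2),
$$\kappa_n(\Gamma_n,B_n)=P(X\cap B_n=\emptyset\mid\gamma_{x_n}).$$
The expectations converge to $\Phi(B)$, by Lemma 4.1(a).

Use the coupling (R). On $\{\Gamma\cap B=\emptyset\}$, Lemma 4.2 gives almost sure convergence to $\kappa(\Gamma,B)$. On the complementary event, $d(\Gamma_n,B_n)\to0$. For $\delta,\rho<d(B,Z)/3$ and large $n$,
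$$E\big[\kappa_n(\Gamma_n,B_n);\ d(\Gamma_n,B_n)\le\delta\big]\le P\big(0<d(X,B_n)\le\delta\big)\le e_n(B_n;\delta,\rho),$$
where $X$ is viewed as a set of vertices. So the complementary event contributes nothing in the limit. ∎

### 4.4 Test sets

Fix a regular set $S\subset K\setminus Z$. For a regular set $A\supset Z$ disjoint from $S$, put
$$u_A(y)=P_y(\tau_S<\tau_A).$$
Take regular sequences $S_n\to S$ and $A_n\to A$ with $A_n\supset Z_n$. Let $u_n(y)=P^n_y(\tau_{S_n}<\tau_{A_n})$. By Lemma 4.1(a), $u_n(y_n)\to u_A(y)$ whenever $y_n\to y$. In particular, $u_A$ is continuous on $K$.

**Lemma 4.4.** *Given $y^1,\dots,y^m\in K$, there is an almost surely regular random set $\eta\supset S$ such that, for every regular $A\supset Z$,*
$$E\,\kappa(A,\eta)=\kappa(A,S)\prod_{i=1}^mu_A(y^i).$$
*Both sides are zero if $A$ meets $S$.*

*Proof.* Let $Y^1,\dots,Y^m$ be independent walks from $y^i_n\to y^i$, stopped at $F_n=S_n\cup Z_n$. Start with $W=F_n$, and read the walks one after another by these rules.

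- If the current position is outside $W$, follow the walk until it hits $W$. Record the loop erasure of this piece and add it to $W$.
- If the current position is in $W\setminus F_n$, read and record one step.
- If the current position is in $F_n$, record it and pass to the next walk.

Let $\eta_n$ be the union of $S_n$ and all recorded vertices. This procedure is a partial run of Wilson's algorithm rooted at $F_n$, with adaptively chosen starting points. So (R) gives a subsequence along which $\eta_n$ is almost surely regular and converges to a set $\eta$. Nothing so far depends on $A$.

Now let $A$ be disjoint from $S$. The later evolution of the procedure depends on each piece only through its loop erasure. Hence, given the record, the pieces are independent, and (2.2) applies to each of them with the current $W$ as absorbing set. A loop that meets $\eta_n$ and avoids $S_n$ is counted exactly once, at the first of its vertices added to $W$. Therefore
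$$\kappa_n(A_n,S_n)\,P(\text{all }Y^i\text{ avoid }A_n\mid\text{record})=\kappa_n(A_n,\eta_n).\tag{4.2}$$
The expectation of the left side tends to $\kappa(A,S)\prod_iu_A(y^i)$.

On $\{\eta\cap A=\emptyset\}$, the right side converges to $\kappa(A,\eta)$ by Lemma 4.2. For the complementary event, take $\delta,\rho<d(A,S)/3$. If $d(\eta_n,A_n)\le\delta$ and all the walks avoid $A_n$, then one of them comes within $\delta$ of $A_n$ and afterwards reaches $S_n$ without hitting $A_n$. So (4.2) gives
$$E\big[\kappa_n(A_n,\eta_n);\ d(\eta_n,A_n)\le\delta\big]\le m\,e_n(A_n;\delta,\rho).$$
Thus the complementary event contributes nothing in the limit. ∎

### 4.5 Uniqueness of the limit

Take $\eta$ independent of $\Gamma$. Computing $E\kappa(\Gamma,\eta)$ with Lemmas 4.3 and 4.4 gives
$$E\Big[\kappa(\Gamma,S)\prod_{i=1}^mu_\Gamma(y^i)\Big]=E\,\Phi(\eta).$$
The same $\eta$ serves for every subsequential limit $\Gamma$. Since $0\le u_\Gamma\le1$, these moments determine the finite measure
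$$\nu_S(\cdot)=E\big[\kappa(\Gamma,S);\ u_\Gamma\in\cdot\,\big]$$
on $C(K)$. So $\nu_S$ does not depend on the subsequence.

We now remove the weight. Let $A\supset Z$ be regular and disjoint from $S$, and put $A'=\{u_A=0\}$. This compact set contains $A$ and misses $S$. If $y\in A'\setminus A$, then Lemma 2.1 applied to $u_n$ shows that $u_A$ vanishes near $y$. So the boundary of $A'$ in $K$ lies in $A$.

A curve in $K$ started outside $A'$ therefore enters $A'$ and $A$ at the same time. For large $j$, the points $y_{ji}$ that contribute to (4.1) with $B=S$ lie outside $A'$. Hence $\kappa(A',S)=\kappa(A,S)>0$. It follows that
$$P(\Gamma\cap S=\emptyset)=\int\frac{\nu_S(du)}{\kappa(\{u=0\},S)},$$
which does not depend on the subsequence.

By Lemma 4.1(c), the same is true of $P(\Gamma\cap S_0=\emptyset)$ for every compact $S_0\subset K\setminus Z$. These probabilities determine the law of $\Gamma$.

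Consider the simple curves from $x$ that meet $Z$ only at their endpoint. On this Borel set, the map $\gamma\mapsto\gamma\cup Z$ is continuous and injective, so its inverse is Borel. By §4.1 and tightness, $\gamma_{x_n}$ converges in law as a curve.

Finally, take two sequences of chains with the same limiting data and interleave them. In this section, (G) and (P) were used only through Lemma 2.1, Lemma 4.1(c), and Theorem 1.2 for the original and stopped walks. These hold for the interleaved sequence because they hold for both parts. So the two limits agree. This proves Theorem 1.1 for $m=1$.

### 4.6 Several branches

We use induction on $m$. Let $F_n$ be the union of $Z_n$ and the first $m-1$ branches. Along a subsequence, (R) lets us assume that these branches converge and that $F_n\to F$ is regular, almost surely.

Given these branches, the part of the next branch up to $F_n$ is a LERW stopped at $F_n$. Apply the case $m=1$ to the stopped walk. The conditional law of this piece converges to a law determined by $F$, $(P_x)$ and $x^m$. The limit piece is simple and meets $F$ only at its endpoint. Any two subsequences can be coupled to have the same first $m-1$ limit branches. So the joint law of all the pieces converges.

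Each limit piece is simple and meets the earlier ones only at its endpoint. By induction on the pieces, if vertices $v_n$ of the discrete pieces converge to $v$, then $\gamma_{v_n}$ converges to the path from $v$ to $Z$ along the limit pieces. Applying this to the attachment points gives joint convergence of the full branches. ∎

## 5. Applications

### 5.1 A criterion for (I)

Consider a reversible continuous-time walk with heat kernel $q_t$ relative to vertex weights $\pi$. Put $T=r^{d_w}$. Suppose the following hold uniformly over the balls under consideration, for $x\in B(z,2r)$ and $u\in B(z,r)$.

1. $\pi(B(z,r))\asymp r^{d_f}$, and $q_t(x,u)\asymp r^{-d_f}$ for $T\le t\le2T$.
2. The probability of leaving $B(z,\lambda r)$ from $x$ by time $2T$ is arbitrarily small for large $\lambda$.
3. $\int_0^{2T}t\,q_t(u,u)\,dt\le CT^2r^{-d_f}$.

Then (I) holds. To see this, let $L_u,L'_u$ be the times that the two walks spend at $u$ during $[T,2T]$, and put $J=\sum_{u\in B(z,r)}L_uL_u'/\pi_u$. Condition 1 gives $EJ\ge cT^2r^{-d_f}$.

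With $g=\int_0^Tq_t\,dt$, the Markov property and the semigroup property give
$$E[L_uL_v]\le CTr^{-d_f}g(u,v)\pi_u\pi_v,\qquad\sum_vg(u,v)^2\pi_v\le\int_0^{2T}t\,q_t(u,u)\,dt.$$
Hence $EJ^2\le CT^4r^{-2d_f}$ and $P(J>0)\ge c$. By condition 2, for large $C_0$ we lose at most $c/2$ by stopping the walks on leaving $B(z,C_0r)$.

Conditions 1 and 2 alone give the ball-hitting estimate (3.1).

### 5.2 Proof of Corollary 1.3

Let the carpet retain $N$ subcubes of side $1/L$. We use two published inputs.

**Heat kernel bounds** [BB1, BB2]. On the infinite carpet graph, balls have volume comparable to $r^{d_f}$, and the elliptic and parabolic Harnack inequalities hold. The walk with rate one along each edge satisfies upper and lower bounds of the form
$$q_t(x,y)\asymp t^{-d_f/d_w}\exp\big(-c(|x-y|^{d_w}/t)^{1/(d_w-1)}\big),\qquad t\ge1\vee|x-y|,\tag{5.1}$$
with different constants in the two bounds. It also satisfies the corresponding exit-time estimate.

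**Uniqueness** [BBKT, Theorem 1.2 and Definition 2.15]. For a level-$k$ cell $S$, let $\varphi_S$ be the map that folds $K$ onto $S$ by reflections. Put $U_Sg=g\circ\varphi_S$ and $\Pi_Sf=U_S(f|_S)$. Up to a scalar, there is only one nonzero conservative local regular Dirichlet form $(\mathcal E,\mathcal F)$ on $L^2(K)$ such that, at every level $k$:

- (i) $\Pi_S\mathcal F\subset\mathcal F$;
- (ii) the forms $g\mapsto\mathcal E(U_Sg)$ correspond under all isometries between cells;
- (iii) $\mathcal E(f)=N^{-k}\sum_S\mathcal E(\Pi_Sf)$.

By [BBKT, Proposition 2.21], given (i), condition (iii) holds if the semigroup commutes with $N^{-k}\sum_S\Pi_S$. This operator is the orthogonal projection onto the common range of the $U_S$.

*Convergence of the walks.* Run the walk on $V_n$ with rate $L^{nd_w}$ along each edge, without stopping it. Denote its semigroup by $T^n_t$ and its energy by $\mathcal E_n$. This walk is the folded image of the rescaled walk on the infinite graph. So it inherits the rescaled bounds (5.1) up to time one.

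The exit estimate gives tightness, and the parabolic Harnack inequality gives equicontinuity of the rescaled heat kernels. Hence every subsequence has a further subsequence along which the kernels converge, and the walks converge from all convergent sequences of starting points. The limit is a conservative symmetric Feller diffusion on $K$. Its Dirichlet form $\mathcal E$ is nonzero, local and regular. Let $T_t$ be its semigroup, and put $\mathcal E^{(t)}(f)=t^{-1}\langle f,f-T_tf\rangle$. This increases to $\mathcal E(f)$ as $t\downarrow0$.

Folding onto $S$ collapses the edges between different level-$k$ cells. Therefore $T_t^nU_S=U_ST_t^{n,S}$, where $T^{n,S}_t$ is the semigroup of the subgraph in $S$. In the limit, the self-adjoint operator $T_t$ preserves the range of $U_S$, so it commutes with the projection. Also, $\mathcal E^{(t)}(U_Sg)$ is invariant under isometries between cells, which gives (ii).

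For (i), note that $\mathcal E_n(\Pi_Sf)\le N^k\mathcal E_n(f)$. Apply this to $T^n_sf$, and use the spectral inequalities $(1-e^{-t\lambda})/t\le\lambda$ and $\lambda e^{-2s\lambda}\le(1-e^{-2s\lambda})/(2s)$. Letting $n\to\infty$ gives
$$\mathcal E^{(t)}(\Pi_ST_sf)\le N^k\mathcal E^{(2s)}(f).$$
This holds first for continuous $f$, and then by density for all $f\in L^2$. Let $s\to0$ and then $t\to0$ to obtain (i).

Thus every subsequential limit is Brownian motion $W$ on $K$, up to a linear time change. Near each of its points and at each small scale, $Z_n$ contains a ball of comparable radius. By (3.1), $Z_n$ is regular. The proof of Lemma 4.1(a) now gives (C) along the full sequence.

*The case $d_f<2d_w$.* The bound $q_t(u,u)\le C(1\vee t)^{-d_f/d_w}$ gives condition 3 of §5.1. So (I) holds on the infinite graph. Folding is 1-Lipschitz, it preserves intersections, and harmonic functions lift under it. Hence (H) and (I) pass to $V_n$. Condition (G) holds with $\xi_n=CL^{-n}$, and Theorem 1.1 applies.

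*The case $d_f\ge2d_w$.* We use the classical argument for the absence of double points. Put $a=d_f-d_w\ge d_w$. By (5.1), the 1-resolvent density of $W$ is comparable to $|x-y|^{-a}$. So $W$ hits $B(y,r)$ by time $t$ with probability at most $C_t(r/|x-y|)^a$.

Summing over an $r$-net, the expected number of net balls met by $W[0,t]$ is at most $C_tr^{-d_w}\le C_tr^{-a}$. By Fatou's lemma, $W[0,t]$ almost surely has finite $a$-dimensional Hausdorff measure. Such a set carries no nonzero measure of finite Riesz $a$-energy [M, Theorem 8.7]. It therefore has zero capacity for $W$, and it is polar because $W$ has transition densities.

The Markov property at rational times shows that $W$ is injective. If paths converge to a simple curve, the diameters of their closed subpaths tend uniformly to zero. Their loop erasures then have the same limit. ∎

### 5.3 Proof of Corollary 1.4

Take $V_n=\{v\in n^{-1}\mathcal C:|v|\le2\}$, $Z_n=\{v\in V_n:|v|\ge1\}$ and $\xi_n=n^{-1/2}$. Condition (D) and the bound on $|V_n|$ are immediate.

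Barlow [B] proved cubic volume growth, two-sided Gaussian heat kernel bounds, exit estimates and the elliptic Harnack inequality on $\mathcal C$. These hold around each vertex above a random scale with a stretched-exponential tail. Graph and Euclidean distances are comparable above such a scale [AP]. By Borel–Cantelli, almost surely for large $n$, these scales are at most a power of $\log n$ throughout the relevant box.

In lattice units, (H) and conditions 1 and 2 of §5.1 therefore hold for $\sqrt n\le r\le n$, with $d_f=3$ and $d_w=2$. Since $q_t\le1$ at all times,
$$\int_0^{2r^2}t\,q_t(u,u)\,dt\le(\log n)^C+Cr\le C'r.$$
This is condition 3, so (G) holds.

The quenched invariance principle [BeB, MP] states that the rescaled walk from a fixed cluster vertex converges to a nondegenerate isotropic Brownian motion. We need it for moving starting points. By Egorov's theorem, the convergence is uniform over a translation-covariant set of cluster vertices of positive density. By the ergodic theorem, every $x$ is a limit of points $x_n'$ in the rescaled copy of this set.

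Let $x_n\to x$ be arbitrary. By Lemma 2.1 for the unstopped walk, the exit distributions of any fixed small ball about $x$, seen from $x_n$ and from $x'_n$, differ by $o(1)$ in total variation. So the two walks have the same limit as curves. Stopping at the unit sphere is almost surely continuous for Brownian motion, and (C) follows.

The limiting laws $P_x$ are the same as for the full lattice, which also satisfies (C) and (G). Theorem 1.1 completes the proof. ∎
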